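\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\renewcommand{\a}{\mathfrak a}
\newcommand{\g}{\mathfrak g}
\renewcommand{\t}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\vol}{\mathop{\rm vol}\nolimits}
\newcommand{\av}{\mathop{\rm av}\nolimits}
\newcommand{\Tell}{T_{\mathrm{ell}}}
\newcommand{\Tdisc}{T_{\mathrm{disc}}}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\qed}{\hfill $\Box$\medskip}
\newenvironment{proof}{\par{\it Proof. }}{\qed\smallskip}

\begin{document}

\title{The Fourier transforms of weighted orbital integrals on real groups of arbitrary rank}
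\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Fourier transforms of Arthur's invariant distributions $I_M(\gamma)$ at regular elements, for all connected reductive groups over~$\R$. We first show that they approach explicit functions at an exponential rate as $\gamma$ tends to infinity. This proves the asymptotic formula on the Schwartz space, which Hoffmann had derived under an assumption, and corrects a constant in it. Then we give a closed formula for the standard solutions of the underlying holonomic system. Finally, we obtain all the coefficients of the Fourier transforms with respect to these solutions from a finite algebraic recursion.
\end{abstract}

\section*{Introduction}

The geometric side of the invariant trace formula is assembled from local distributions $I_M(\gamma)$, which arise from weighted orbital integrals by the subtraction of weighted characters. Here $M$ is a Levi subgroup of a connected reductive group~$G$. We work over~$\R$ and take $\gamma\in M(\R)$ regular in~$G$. Arthur~\cite{a-Ftr} showed that $I_M(\gamma,f)$ is obtained by integrating the tempered characters of $f$ against smooth functions $\Phi_{M,L}(\gamma,\tau)$, where $\tau$ runs through the discrete part of the tempered dual of a Levi subgroup~$L$. Our purpose is to compute these functions.

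For $M=G$ this is the Fourier inversion of ordinary orbital integrals, due to Herb~\cite{he} and, in greater generality, Bouaziz~\cite{bo}. For $L=G$ and elliptic $\gamma$ one gets characters~\cite{a-ds,a-Ftr}. The group $\mathrm{SL}(2,\R)$ was treated in~\cite{ahs} and the groups of real rank one in~\cite{ho-1}. Hoffmann~\cite{ho-2} then proved that the $\Phi_{M,L}$ satisfy a holonomic system with a basis of standard solutions $\Psi_M^P$, so that
\[
\Phi_{M,L}(\exp Y,\tau)=\sum_\mu\sum_{S\supset M}c^P_{S,L}(\tau,\mu)\,\Psi_M^{P\cap S}(Y,\mu)
\]
on the chamber of a parabolic subgroup~$P$, provided that the infinitesimal character of $\tau$ is free of resonances. This leaves two problems: to find the $\Psi_M^P$ and to find the coefficients. According to the report~\cite{ho-5}, the first has been solved up to rank three (the symplectic case with Dietz) and the second up to rank two. See also the survey~\cite{ho-3}, on which the recent work~\cite{wcp} on $\mathrm{GL}(3)$ relies at the real place.

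The closest work in general rank is Hoffmann's paper~\cite{ho-4}. Its main theorem extends Arthur's asymptotic formula~\cite{a-asym} from the Hecke algebra to the Schwartz space, assuming that the limit exists there and is tempered. It expresses the limit through explicit functions~$\Phi_{P,L}$. From this, Hoffmann obtains some of the coefficients that belong to non-decreasing exponents.

We prove three theorems, with no restriction on~$G$. Theorem~\ref{asym} says that $\Phi_{M,L}-\Phi_{P,L}$ is exponentially small on the chamber of~$P$, with polynomial dependence on~$\tau$. The asymptotic formula for Schwartz functions follows unconditionally and with a rate of convergence. It turns out that a power of $\frac12$ in the formula of~\cite{ho-4} has to be replaced by a solid angle. Theorem~\ref{standard} is a closed formula for the standard solutions. Theorem~\ref{main} shows that the above expansion survives the resonances and determines all of its coefficients. They are finite sums of products of Herb's coefficients, logarithmic derivatives of Plancherel densities and elementary factors like $1/s$ and $\pi/\sin\pi s$. These sums come from a recursion of depth at most $\dim\a_M^G$, and we do not claim that they are free of cancellation. The formula applies to a dense open set of pairs $(\gamma,\tau)$, and the remaining values are limits.

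The plan of combining differential equations, jump relations and asymptotics is that of \cite{ho-1,ho-3,a-par}, and Arthur's formula for the Hecke algebra is an essential input. His multiplier only detects wave packets that travel at full speed. We exclude the slower ones by a support argument. The shape of Theorem~\ref{standard} was suggested by the alcove walk formula of Ram and Yip~\cite{ry}, the Casimir equation being a Calogero--Moser equation with nilpotent coupling constants. That theorem gives the behaviour of the standard solutions at the walls, which was the missing ingredient in~\cite{ho-4}.

\section{Invariant distributions and their kernels}

We fix a minimal Levi subgroup $M_0$ of $G$ and a maximal compact subgroup $K$ in good position. We also fix an invariant form on $\g(\R)$ that is negative definite on the Lie algebra of $K$ and positive definite on its orthogonal complement. The symbols $\CL$, $\CL(M)$, $\CP(M)$, $W_0^G$, $\a_M$, $\a_P^+$ and $d_{L_1}^G(L,S)$ are used as in~\cite{ho-4}. So are the Hecke algebra $\CH(G)$, the Schwartz space $\CC(G)$ and its image $\CI(G)$ under the invariant Fourier transform $f\mapsto\hat f$.

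A maximal $\R$-torus $T$ lies in a smallest Levi subgroup $M_T$, which we assume to be in~$\CL$. Let $W$ be the Weyl group of $(\g,\t)$. We write $\Sigma^S$ and $\Sigma_P$ for the sets of roots of $\t$ in a Levi subgroup $S$ and in the unipotent radical of~$P$. Thus $\Sigma^{M_T}$ consists of the imaginary roots. The real span $\t_\R$ of the cocharacters is a Euclidean space, and real and imaginary parts in $\t$ and $\t^*$ refer to it. The form provides the Haar measures on $T(\R)$ and $\a_M$, and $i\a_M^*$ carries the dual measure.

For $T\subset M$ and regular $\gamma\in T(\R)$, the weighted orbital integral is
\[
J_M(\gamma,f)=|D(\gamma)|^{1/2}\int_{T(\R)\backslash G(\R)}f(x^{-1}\gamma x)v_M(x)\,dx,
\]
where $v_M(x)$ is the volume of the convex hull of the points $-H_P(x)$, $P\in\CP(M)$. The invariant distributions $I_M=I_M^G$ are defined by
\begin{equation}\label{defI}
J_M(\gamma,f)=\sum_{S\in\CL(M)}\hat I_M^S(\gamma,\phi_S(f)),
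\end{equation}
where $\phi_S:\CC(G)\to\CI(S)$ is the canonically normalised weighted character~\cite{a-norm}.

Every elliptic tempered virtual character of $L_1\in\CL$ has the form $\tau_\lambda$, where $\lambda\in i\a_{L_1}^*$ and $\tau$ is in the discrete set $\Tell(L_1)^1$ of those with trivial central character on $\exp\a_{L_1}$ (see~\cite{a-temp}). For $L\supset L_1$ we put
\[
T_{L_1}^L=\{\tau_\lambda:\tau\in\Tell(L_1)^1,\ \lambda\in i\a_L^*\}
\]
and give this set the measure~$d\lambda$ on each component. The infinitesimal character $\chi$ of $\tau_\lambda^G$ corresponds to a $W$-orbit $\t^*(\tau_\lambda)$, whose elements have a common norm $\|\tau_\lambda\|$. They are $G(\C)$-conjugate to $\mu_0+\lambda$, where $\mu_0$ depends only on~$\tau$, is orthogonal to $\a_{L_1}$, and is one half of an algebraic character of a maximal torus. In particular, $\mu_0$ is real.

We shall use the following known facts.

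\medskip\noindent{\bf 1.} By \cite[Theorem 4.1]{a-Ftr},
\begin{equation}\label{kernel}
I_M(\gamma,f)=\sum_{L_1\subset L}\frac{|W_0^{L_1}|}{|W_0^G|}\int_{T_{L_1}^L}\Phi_{M,L}(\gamma,\check\tau)\hat f_{L_1}(\tau)\,d\tau .
\end{equation}
The $\Phi_{M,L}$ are smooth, and their derivatives in $\gamma$ and $\tau$ are polynomially bounded in~$\|\tau\|$, locally uniformly in~$\gamma$. They vanish unless $\tau^L\in\Tdisc(L)$. (We have absorbed the constants $k^L(\tau)$ of~\cite{ho-4} into them.) By a \emph{kernel} we mean a family of continuous, polynomially bounded functions on the sets $T_{L_1}^L$ with the same $W_0^G$-symmetry as these. The measures on different subspaces $i\a_L^*$ are mutually singular. By the trace Paley--Wiener theorem~\cite{a-PW}, a kernel is therefore determined by the distribution that it defines.

\medskip\noindent{\bf 2.} The function $\Phi_{G,L}(\gamma,\tau)$ vanishes unless $L=L_1$. For $\gamma\in T(\R)$ it is, by descent, a linear combination of the functions $\Phi^{M_T}_{M_T,wL}(\gamma,w\tau)$ with $w\in W_0^G$ and $wL\subset M_T$. These are explicitly known~\cite{he,bo}.

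\medskip\noindent{\bf 3.} For fixed $L$ and~$\tau$, the functions $\Phi_S=\Phi_{S,L}(\cdot,\tau)$ on $T(\R)$ satisfy
\begin{equation}\label{system}
\chi(z)\Phi_S=\partial(z)\Phi_S+\sum_{S'\supsetneq S}\partial_S^{S'}(\gamma,z)\Phi_{S'},\qquad z\in Z(\g)=S(\t)^W.
\end{equation}
The $I_S(\gamma,f)$ satisfy the same equations with $I_S(\gamma,zf)$ on the left~\cite{a-loc,a-Ftr}. The following is proved in~\cite{ho-2}. The coefficients of $\partial_S^{S'}$ are rational functions without poles on the regular set. If $P\in\CP(M)$ and $M\subset S$, they are power series without constant term in the $\gamma^{-\alpha}$, $\alpha\in\Sigma_P$, on the sector where all these have modulus less than~1. The system is holonomic, and its local solutions form a holomorphic vector bundle over the space of all~$\chi$.

\medskip\noindent{\bf 4.} On any set where all $|\gamma^\alpha-1|$ are bounded away from zero, $|I_S(\gamma,f)|$ is bounded by a continuous seminorm of $f$ times a polynomial in $|H_{M_T}(\gamma)|$ (see \cite[Corollary 7.4]{a-ds} and \cite[p.~213]{a-Ftr}). The same follows for all derivatives in~$\gamma$ from the differential equations and interior elliptic estimates, because the homogeneous generators of $S(\t)^W$ have no common zero except~$0$.

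\section{Residues and solid angles}

Let $L_1\subset M$, $P\in\CP(M)$ and $\tau\in\Tell(L_1)^1$. For a reduced root $\beta$ of $\a_{L_1}$, the partial Plancherel density $\mu_\beta(\tau_\lambda)$ is a function of $z=\lambda(\check\beta)$. Let $2m_\beta(z)$ be its logarithmic derivative and $2n_\beta(\tau)$ its order at $z=0$. Then $m_\beta(z)-n_\beta(\tau)/z$ is smooth on $i\R$, with derivatives that are polynomially bounded in $z$ and~$\|\tau\|$. Arthur's function $m_M$ is given by
\begin{equation}\label{mM}
m_M(\tau_\lambda,P)=\sum_F\vol(\check F_M)\prod_{\beta\in F}m_\beta(\lambda(\check\beta))
\end{equation}
(see \cite[\S\S3--4]{ho-4}, where the opposite roots are used). Here $F$ runs through the sets of reduced roots of $\a_{L_1}$ in the unipotent radical of~$P$ whose coroots project to a basis $\check F_M$ of~$\a_M^G$, and $\vol$ is the volume of the parallelepiped spanned by a basis.

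Let $m_\beta^\pm$ be the boundary values of $m_\beta$ from $\pm\Re z>0$, and let $m_M^+$ be given by (\ref{mM}) with $m_\beta^+$ in place of~$m_\beta$. For $\gamma$ regular in $M$ we define
\begin{equation}\label{IP}
I_P(\gamma,f)=\sum_{L_1\subset M}\frac{|W_0^{L_1}|}{|W_0^M|}\int_{\Tell(L_1)}\Phi^M_{M,L_1}(\gamma,\check\tau)\hat f_{L_1}(\tau)\,m_M^+(\tau,P)\,d\tau .
\end{equation}
For $X\in\a_M$ let $\gamma_X=\gamma\exp X$, and let $f_X$ have the Fourier transform $\hat\alpha_X\hat f$, where
\[
\hat\alpha_X(\tau_\lambda)=\sum_u e^{\lambda(uX)}.
\]
The sum runs over the embeddings $u:\a_M\to\a_{M_1}$ induced by $W_0^G$, where $M_1$ carries the square-integrable representation underlying~$\tau$. Finally, let $\a_P^r$ be the set of $X\in\a_M$ with $\alpha(X)\ge r|X|$ for all $\alpha\in\Sigma_P$, where $r>0$. Arthur's asymptotic formula \cite[Corollary~6.2]{a-asym} states that
\begin{equation}\label{arthur}
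\lim_{X\to\infty,\ X\in\a_P^r}I_M(\gamma_X,f_X)=I_P(\gamma,f)\qquad\mbox{for }f\in\CH(G).
\end{equation}
It is usually written with a contour moved slightly into $(\a_P^*)^+$, which for such $f$ amounts to~(\ref{IP}). Note that our $\hat\alpha_X$ is a sum, whereas an average is displayed in~\cite{ho-4}. The sum is the normalisation that matches~(\ref{IP}), and the example at the end of the paper provides a check on this.

\begin{lemma}\label{cone}
The distribution $I_P(\gamma)$ is tempered. Fix $r,c>0$. In the term of (\ref{IP}) belonging to~$L_1$, replace $\gamma$ by $\gamma_X$ and $\hat f_{L_1}(\tau_\lambda)$ by $h(\tau_\lambda)e^{\lambda(Y)}$, where $h$ is a Schwartz function, $X\in\a_P^r$, $Y\in\a_{L_1}$ and $(X,X-Y)\ge c|X|^2$. For every $n$, the result is bounded by a continuous seminorm of $h$ times $(1+|X|)^{-n}$. The same bound, with a seminorm of~$f$, holds for $I_P(\gamma_X,f_X)-I_P(\gamma,f)$.
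\end{lemma}

\begin{proof}
Passing from $\gamma$ to $\gamma_X$ multiplies the integrand by $e^{-\lambda(X)}$. We have $m_\beta^+(z)=zm_\beta(z)\int_0^\infty e^{-sz}\,ds$, where $zm_\beta(z)$ is smooth and slowly increasing. Hence the contribution of $F$ is
\[
\int_{s_\beta\ge0}\tilde h\Bigl(X-Y+\sum_{\beta\in F}s_\beta\check\beta\Bigr)\,ds
\]
for a Schwartz function $\tilde h$ on $\a_{L_1}$ that depends continuously on~$h$. This proves temperedness. Taking the inner product with $X$, we see that the argument of $\tilde h$ has norm at least $c'(|X|+\sum s_\beta)$, which gives the bound.

In $I_P(\gamma_X,f_X)$, the inclusion map $u$ contributes $I_P(\gamma,f)$. Any other $u$ moves every nonzero $X\in\a_P^r$, so that $(X,X-uX)=\frac12|X-uX|^2\ge c|X|^2$ by compactness.
\end{proof}

We want to bring $I_P$ into the form~(\ref{kernel}). Let $h$ be a Schwartz function on $i\a_L^*$ and $\Pi$ a product of real linear forms. We define the \emph{averaged value} $\av\int h/\Pi$ as the mean of
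\[
\lim_{\eps\to+0}\int_{i\a_L^*}\frac{h(\lambda)}{\Pi(\lambda+\eps\eta)}\,d\lambda
\]
over the unit vectors $\eta\in\a_L^*$. It is unchanged if $h$ and $\Pi$ are multiplied by the same linear form. Thus it depends only on the quotient $h/\Pi$, is linear in it, and is invariant under isometries. If $h/\Pi$ is locally bounded, then $h$ is divisible by~$\Pi$, and we get the ordinary integral.

For a linearly independent set $F$ of roots, let $\vartheta(F)$ be the solid angle of the cone spanned by~$\check F$, as a fraction of its linear span, with $\vartheta(\emptyset)=1$. We put
\begin{equation}\label{nL}
n^L(\tau)=\sum_F\vartheta(F)\prod_{\beta\in F}n_\beta(\tau),
\end{equation}
where $F$ runs through the bases of $(\a_{L_1}^L)^*$ consisting of reduced roots of a fixed element of $\CP^L(L_1)$. The choice of that element is immaterial, since the stabiliser of $\tau$ permutes the chambers of the roots with $n_\beta(\tau)\ne0$ transitively \cite[Lemma~1]{ho-4}. For $\tau\in T_{L_1}^L$ outside finitely many hyperplanes in each component, let
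\begin{multline}\label{PhiP}
\Phi_{P,L}(\gamma,\tau)=n^L(\tau)\sum_{S\in\CL(L_1)}d_{L_1}^G(L,S)\\
\times\sum_{\substack{w\in W_0^G/W_0^M\\L_1\subset wM\subset S}}\Phi^{wM}_{wM,L_1}(w\gamma,\tau)\,m_{wM}^S(\check\tau,wP\cap S).
\end{multline}
This is the expression of \cite[Corollary~1]{ho-4}, except that there $2^{-|F|}$ stands in place of~$\vartheta(F)$.

\begin{lemma}\label{residue}
$I_P(\gamma,f)$ is given by the right-hand side of (\ref{kernel}), with $\Phi_{P,L}$ in place of $\Phi_{M,L}$ and with averaged values in place of integrals.
\end{lemma}

\begin{proof}
We have $m_\beta^-=m_\beta^+-n_\beta\delta_\beta$, where $\delta_\beta$ is the delta function at $z=0$ for the measure $dz/2\pi i$. Fix $F$ in~(\ref{mM}). Let $F'\subset F$, let $\a_L$ be the kernel of $F'$, and put $F''=F\setminus F'$. On $i\a_L^*$ we have
\[
\av\prod_{\beta\in F''}m_\beta=\sum_{F'\subset F_1\subset F}(-1)^{|F_1\setminus F'|}\vartheta(F',F_1)\prod_{\beta\in F_1\setminus F'}n_\beta\delta_\beta\prod_{\beta\in F\setminus F_1}m_\beta^+ .
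\]
Here $\vartheta(F',F_1)$ is the proportion of those $\eta\in\a_L^*$ that are negative on the coroots of $F_1\setminus F'$. This is the external angle of the cone spanned by $\check F_1$ at its face spanned by~$\check F'$. McMullen's angle-sum relation~\cite{mc} says that
\[
\sum_{F'\subset F_1}(-1)^{|F'|}\vartheta(F')\vartheta(F',F_1)=0\qquad\mbox{for }F_1\ne\emptyset.
\]
It follows that
\[
\prod_{\beta\in F}m_\beta^+=\sum_{F'\subset F}\vartheta(F')\prod_{\beta\in F'}n_\beta\delta_\beta\cdot\av\prod_{\beta\in F''}m_\beta .
\]
The measure $\vol(\check F')\prod_{\beta\in F'}\delta_\beta\,d\lambda$ is our measure on $i\a_L^*$. If $\a_S$ is the kernel of $F''$ in~$\a_M$, then
\[
\vol(\check F_M)=d_{L_1}^G(L,S)\vol(\check F')\vol(\check F''_M).
\]
Given $L$ and $S$ with $d_{L_1}^G(L,S)\ne0$, the sets $F'$ and $F''$ vary independently. The sum over $F'$ yields $n^L(\tau)$, formed with $P\cap L$, and the sum over $F''$ yields $m_M^S(\tau_\lambda,P\cap S)$. It remains to average over the $W_0^G$-conjugates of all the data, which does not change $I_P(\gamma,f)$.
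\end{proof}

{\noindent\it Example.} Let $G=\mathrm{SL}(3,\C)$ and $M=M_0$. Suppose that $H_M(\gamma)=0$ and that $\hat f$ is a radial function on the spherical principal series and zero elsewhere. Then $m_\beta(z)=1/z$. The proof of Lemma~\ref{cone} expresses $I_P(\gamma,f)$ as the sum of the integrals of a radial function over cones of $60$, $60$ and $120$ degrees. Up to the normalisation of measures, this is $\frac23\hat f(0)$. The terms of (\ref{PhiP}) with $L\ne G$ vanish, so $n^G$ must be $\frac23$, whereas the constant of~\cite{ho-4} is $\frac34$. The reason is that the principal value of $1/z_1z_2$ changes when a neighbourhood of a third line through the origin is removed as well. The two constants agree if the roots with $n_\beta\ne0$ are mutually orthogonal up to sign.

\section{Growth along rays}

In this section $T\subset M$ and $P\in\CP(M)$. We fix a regular $\gamma\in T(\R)$ such that $|\gamma^\alpha|>1$ for all $\alpha\in\Sigma_P$. We write $\langle X,\tau\rangle=1+|X|+\|\tau\|$. The constants $C$, $N$ and $\delta>0$ may change from line to line. For $\xi\in\a_M$ we put
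\[
q(x)=\prod_{w\in W}(x-w\mu(\xi)),\qquad\mu\in\t^*(\tau).
\]

\begin{lemma}\label{growth}
Let $X$ vary in the closure of $\a_P^+$.

(i) For $S\in\CL(M)$ and $p\in S(\t)$ we have $|\partial(p)\Phi_{S,L}(\gamma_X,\tau)|\le C\langle X,\tau\rangle^N$.

(ii) Let $\xi\in\a_P^+$ be a rational vector. Then
\[
\Phi_{M,L}(\gamma_{X+t\xi},\tau)=\Phi_L^0(X,t,\tau)+O\bigl(\langle X,\tau\rangle^Ne^{-\delta t}\bigr),\qquad t\ge0,
\]
where $\Phi_L^0$ is a solution of $q(d/dt)\Phi^0_L=0$ with purely imaginary exponents. For fixed $X$ and $t\in\R$, the $\Phi^0_L$ form a kernel, and so do their derivatives in~$t$.
\end{lemma}

\begin{proof}
Let $\xi$ be a rational vector in the closure of $\a_P^+$, and write $\prod_w(x-w\xi)=\sum_jx^jz_j$ with $z_j\in S(\t)^W$. Since $\sum_j\xi^jz_j=0$, the system (\ref{system}) implies
\[
q(\partial(\xi))\Phi_S=\sum_j\partial(\xi)^j\sum_{S'\supsetneq S}\partial_S^{S'}(\cdot,z_j)\Phi_{S'}.
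\]
Apply $\partial(p)$ and restrict to the ray $\gamma_{X+t\xi}$. The vector $u(t)$ of the derivatives of $\partial(p)\Phi_S$ of order less than $|W|$ along the ray satisfies $u'=Au+h$, where $A$ is the companion matrix of~$q$. We assume inductively that (i) holds for all $S'\supsetneq S$. Then $h$ is polynomially bounded in $X$, $t$ and~$\tau$.

The real parts of the eigenvalues of $A$ are locally constant in $\tau$ and lie in a fixed discrete subgroup of~$\R$. Let $E_+$, $E_0$, $E_-$ be the spectral projections for positive, zero and negative real part. By Cauchy's formula, $e^{-tA}E_+$ and $e^{tA}E_-$, with all their derivatives in~$\tau$, are $O((1+\|\tau\|)^Ne^{-\delta t})$ for $t\ge0$. Likewise, $e^{\pm tA}E_0$ is polynomially bounded in $t$ and~$\tau$. Hence
\[
c(\tau)=\lim_{t\to\infty}e^{-tA}E_+u(t)=E_+u(0)+\int_0^\infty e^{-sA}E_+h(s)\,ds
\]
exists, and its components are kernels.

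The entries of $e^{-tA}E_+$ are multipliers of $\CI(G)$ that tend to zero exponentially. If we insert a component of $e^{-tA}E_+u(t)$ as a kernel in~(\ref{kernel}), we get a sum of derivatives of $I_S(\gamma_{X+t\xi})$ evaluated at the products of $\hat f$ with these multipliers. By fact~4, this tends to zero. By dominated convergence, $c$ defines the zero distribution, so that $c=0$. Therefore
\[
u(t)=e^{tA}(1-E_+)u(0)+\int_0^te^{(t-s)A}(1-E_+)h(s)\,ds-\int_t^\infty e^{(t-s)A}E_+h(s)\,ds .
\]
This propagates polynomial bounds, for all~$p$, from $X$ to $X+t\xi$. They hold at $X=0$ by fact~1, and the closed chamber is generated by finitely many rational vectors. This proves~(i).

If $\xi\in\a_P^+$, then (i) and fact~3 give $h(t)=O(\langle X,\tau\rangle^Ne^{-\delta t})$. The last formula shows that the same bound holds for
\[
u(t)-e^{tA}E_0\Bigl(u(0)+\int_0^\infty e^{-sA}E_0h(s)\,ds\Bigr).
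\]
For $S=M$ and $p=1$ this is~(ii).
\end{proof}

\section{The asymptotic formula}

For $X\in\a_P^+$ we put $d_P(X)=\min_{\alpha\in\Sigma_P}\alpha(X)$.

\begin{theo}\label{asym}
Let $P\in\CP(M)$, and let $\gamma\in M(\R)$ be regular in~$M$.

(i) The functions $\Phi_{P,L}(\gamma,\cdot)$ extend smoothly to $T_{L_1}^L$ and form the kernel of~$I_P(\gamma)$.

(ii) If $|\gamma^\alpha|>1$ for all $\alpha\in\Sigma_P$, there are $C,N,\delta>0$ such that
\[
|\Phi_{M,L}(\gamma_X,\tau)-\Phi_{P,L}(\gamma_X,\tau)|\le C\langle X,\tau\rangle^Ne^{-\delta d_P(X)}
\]
for all $X\in\a_P^+$ and all $L$ and~$\tau$.

(iii) For all $r$ and $n$ there is a continuous seminorm $\|\cdot\|_n$ on $\CC(G)$ such that
\[
|I_M(\gamma_X,f_X)-I_P(\gamma,f)|\le\|f\|_n|X|^{-n}
\]
for all $f\in\CC(G)$ and all sufficiently large $X\in\a_P^r$.
\end{theo}

\begin{proof}
For $M=G$ we have $\Phi_{P,L}=\Phi_{M,L}$. So let $M\ne G$, and assume inductively that the theorem holds for the proper Levi subgroups of~$G$. Fix a rational $\xi\in\a_P^+$. It suffices to prove, in the situation of Lemma~\ref{growth}, that
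\begin{equation}\label{ident}
\Phi_L^0(X,t,\tau)=\Phi_{P,L}(\gamma_{X+t\xi},\tau).
\end{equation}
Indeed, both sides are exponential polynomials in~$t$, so (\ref{ident}) holds for all real~$t$. Then $\Phi_{P,L}$ is locally bounded, hence smooth, and (i) follows from Lemma~\ref{residue}. For (ii) we write $X=X'+t\xi$ with $X'$ in the closed chamber and $t$ a fixed multiple of $d_P(X)$. Finally, (iii) follows from (ii), the boundedness of $\hat\alpha_X$ and Lemma~\ref{cone}.

In proving (\ref{ident}) we may take $X=0$. Fix $L_1$ and $\tau\in\Tell(L_1)^1$, with stabiliser $W_\tau$ in the Weyl group of~$\a_{L_1}$. We identify $\t$ with a Cartan subalgebra containing $\a_{L_1}$ in such a way that $\mu_0+\lambda\in\t^*(\tau_\lambda)$. The difference of the two sides of (\ref{ident}) at $\check\tau_{-\lambda}$ has the form
\[
E_L(t,\lambda)=\sum_{Y,j}e_{L,Y,j}(\lambda)\,t^je^{-t\lambda(Y)},\qquad\lambda\in i\a_L^*.
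\]
Here $Y$ runs through the projections to $\a_L$ of the conjugates of $\xi$ in~$\t_\R$, so that $|Y|\le|\xi|$. By Cramer's rule, each $e_{L,Y,j}$ is the quotient of a continuous, polynomially bounded function by a product of real linear forms. Suppose that not all $E_L$ vanish. Choose $(L,Y,j)$ with $e_{L,Y,j}\ne0$ such that first $d=\dim\a_L$ and then $j$ is maximal.

By the trace Paley--Wiener theorem (\cite{cd}, in the form given in~\cite{a-temp}), every Paley--Wiener function of $\lambda$ with the appropriate $W_\tau$-symmetry equals $\hat f_{L_1}(\tau_\lambda)$ for some $f\in\CH(G)$ whose Fourier transform is supported on the conjugates of this component. Choose such a function $\varphi$ that is not identically zero on $i\a_L^*$. We multiply it by an invariant product of powers of squared distances to subspaces of dimension less than~$d$. In this way we arrange that $\varphi$ vanishes on all $i\a_{L'}^*$ of dimension less than~$d$ and cancels all denominators on those of dimension~$d$.

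We consider the functions $f$ with $\hat f_{L_1}(\tau_\lambda)=\varphi(\lambda)h(\lambda)$, where $h$ is a $W_\tau$-invariant Paley--Wiener function. They can be chosen with $K$-types in a fixed finite set. Indeed, $h$ is the restriction to $\mu_0+\a_{L_1,\C}^*$ of a Paley--Wiener function on~$\t^*$. By a lemma of Ra\"\i s~\cite{ra}, the latter is a combination of finitely many fixed polynomials with $W$-invariant Paley--Wiener coefficients. These coefficients act as multipliers on $\CH(G)$ and preserve $K$-types~\cite{a-mult}. After averaging the polynomials over $W_\tau$, we need only realise their finitely many products with~$\varphi$.

We claim that there is a family of multipliers $\hat\alpha^t$, independent of~$h$, with the following two properties.
\begin{itemize}
\item[(a)] $\hat\alpha^t(\tau_\lambda)=\sum_{Y'}a_{Y'}(\lambda)e^{t\lambda(Y')}$, where $Y'\in\a_{L_1}$, $|Y'|\le|Y|$, the $a_{Y'}$ are polynomials, and $a_Y$ does not vanish identically on $i\a_L^*$.
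\item[(b)] If $f^t$ has the Fourier transform $\hat\alpha^t\hat f$, then for every $s\ge0$,
\[
I_M(\gamma_{(t+s)\xi},f^t)-I_P(\gamma_{(t+s)\xi},f^t)\to0\qquad(t\to\infty).
\]
\end{itemize}
This leads to a contradiction as follows. By Lemmas~\ref{residue} and~\ref{growth} and the choice of $d$ and~$\varphi$, the difference in (b) is a nonzero constant times
\[
\sum_{\dim\a_{L'}=d}\ \int_{i\a_{L'}^*}E_{L'}(t+s,\lambda)\hat\alpha^t(\tau_\lambda)\varphi(\lambda)h(\lambda)\,d\lambda,
\]
up to an exponentially small error. Divide by $t^j$ and let $t\to\infty$. By the Riemann--Lebesgue lemma, only the terms in which the two exponentials match survive. Since $h$ and $s$ are arbitrary, we get $e_{L,Y,j}\,a_Y\varphi=0$ on $i\a_L^*$. This is impossible, because $a_Y\varphi$ is a nonzero analytic function.

Suppose first that $|Y|=|\xi|$. Then $Y$ is itself conjugate to~$\xi$. Both lie in $\a_{M_0}$, so $Y=w\xi$ with $w\in W_0^G$. The centraliser $wM$ of $Y$ contains $L$, so that $w$ embeds $\a_M$ into $\a_L$. Thus $\hat\alpha^t=\hat\alpha_{t\xi}$ has property~(a). Property (b) follows from (\ref{arthur}) and Lemma~\ref{cone}.

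Now suppose that $|Y|<|\xi|$. The parameters of the infinitesimal characters of the tempered representations containing one of our $K$-types fill a finite $W$-stable union of sets $\nu_0+i\a'$. Here $\a'$ is a subspace of $\t_\R^*$, and $\nu_0\in\t_\R^*$ is orthogonal to it. Let $Z$ be the union of those $\nu_0+\a'_\C$ for which $\nu_0(Y)\ne0$. None of them contains $\mu_0+\a_{L,\C}^*$, as that would imply $\a_L^*\subset\a'$ and hence $\nu_0(Y)=0$. The stabiliser $W_Y$ of $Y$ preserves~$Z$. So there is a $W_Y$-invariant polynomial $p$ that vanishes on $Z$ but not identically on $\mu_0+i\a_L^*$. We put
\[
\hat\alpha^t(\nu)=\sum_{w\in W}p(w\nu)e^{t(w\nu)(Y)}.
\]
On each set $\nu_0+i\a'$, the terms whose exponent has nonzero real part vanish. What remains is a sum of polynomials times $e^{t\lambda(Y')}$ with $|Y'|\le|Y|$. In particular (a) holds, with $a_Y(\lambda)=|W_Y|\,p(\mu_0+\lambda)$.

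The function $\hat\alpha^t$ is the Fourier--Laplace transform of a $W$-invariant distribution supported on the orbit of~$tY$. Arthur's multiplier theorem \cite[Theorem~III.4.2]{a-mult} provides $f^t\in\CH(G)$ with $\pi(f^t)=\hat\alpha^t(\nu_\pi)\pi(f)$ for all irreducible~$\pi$, where $\nu_\pi$ is the infinitesimal character. It also says that $f^t$ is supported on elements $k_1\exp(H)k_2$ with $|H|\le R+t|Y|$, for some $R$ depending on~$f$. On the conjugacy class of $\gamma_{(t+s)\xi}$ we have $|H|\ge|H_M(\gamma)+(t+s)\xi|$. Hence $J_M(\gamma_{(t+s)\xi},f^t)=0$ for large~$t$, and (\ref{defI}) becomes
\[
I_M(\gamma_{(t+s)\xi},f^t)=-\sum_{S\ne G}\hat I_M^S\bigl(\gamma_{(t+s)\xi},\hat\alpha^t\phi_S(f)\bigr).
\]
By the inductive assumption, we may replace $I_M^S$ by $I^S_{P\cap S}$ with an exponentially small error. As $|Y'|<|\xi|$, Lemma~\ref{cone} shows that the resulting terms tend to zero, and so does $I_P(\gamma_{(t+s)\xi},f^t)$. This proves~(b).
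\end{proof}

\section{The standard solutions}

From now on $P$ denotes an element of $\CP(M_T)$. We regard a solution of (\ref{system}) as a function of $Y=\log\gamma\in\t$ whose values are vectors $v=(v_S)_{S\in\CL(M_T)}$. For a root $\alpha$, let $\check\alpha_S$ be the projection of $\check\alpha$ to $\a_S$, and let $S_\alpha$ be the Levi subgroup with $\a_{S_\alpha}=\a_S\cap\ker\alpha$. We define operators $k_\alpha$ by
\[
(k_\alpha v)_S=|\check\alpha_S|\,v_{S_\alpha}.
\]
By Gram--Schmidt orthogonalisation,
\begin{equation}\label{kprod}
(k_{\alpha_1}\cdots k_{\alpha_r}v)_S=|\check\alpha_{1,S}\wedge\dots\wedge\check\alpha_{r,S}|\,v_{S'},
\end{equation}
where $\a_{S'}$ is the common kernel of the $\alpha_i$ in~$\a_S$. Thus the $k_\alpha$ commute, their product vanishes unless the roots are linearly independent on~$\a_{M_T}$, and
\begin{equation}\label{krefl}
k_\alpha k_{s_\alpha\beta}=k_\alpha k_\beta .
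\end{equation}

If $z$ corresponds to the Laplacian $\Delta$ of our form, then (\ref{system}) reads
\begin{equation}\label{casimir}
\Delta\Phi-\sum_{\alpha\in\Sigma_P}\frac{|\alpha|^2k_\alpha}{(e^{\alpha/2}-e^{-\alpha/2})^2}\,\Phi=(\mu,\mu)\Phi,\qquad\mu\in\t^*(\tau).
\end{equation}
This goes back to~\cite{a-ds}. Let us check the normalisation. For root vectors with $(X_\alpha,X_{-\alpha})=1$, the radial decomposition of the Casimir element applies
\[
-(e^{\alpha/2}-e^{-\alpha/2})^{-2}(X_\alpha X_{-\alpha}+X_{-\alpha}X_\alpha)
\]
to the weight from the left. The second factor multiplies $e^{-\Lambda(H_Q(x))}$, where $Q\in\CP(S)$, by $\pm(\Lambda,\alpha)$ according as $\pm\alpha\in\Sigma_Q$. So it takes $v_S$ to the derivative of that volume under addition of the segment $[-\alpha_S,\alpha_S]$. This derivative is $2|\alpha_S|v_{S_\alpha}=|\alpha|^2|\check\alpha_S|v_{S_\alpha}$.

Let $\Psi^P(Y,\mu)$ be the triangular matrix whose entry at $(S,S')$ is the standard solution $\Psi_S^{P\cap S'}(Y,\mu)$ of \cite[Theorem~5.8]{ho-2}. Its columns solve (\ref{system}) with $\chi(z)=z(\mu)$. For generic $\mu$ they span all solutions when $\mu$ runs through its $W$-orbit, and
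\[
\Psi^P=\sum_\eta b_\eta e^{\mu-\eta},\qquad b_0=1,
\]
where $\eta$ runs through the sums of elements of~$\Sigma_P$.

We shall use the following uniqueness principle. Consider series $\sum b_\eta e^{\mu-\eta}$ over the root lattice such that, for some $H\in\a_P^+$, the numbers $\eta(H)$ for the nonzero $\eta$ that occur are positive and tend to infinity. For generic~$\mu$, such a series solving (\ref{casimir}) is determined by~$b_0$. Indeed, a term with minimal $\eta(H)$ in the difference of two solutions would satisfy $(\mu-\eta,\mu-\eta)=(\mu,\mu)$.

With a root $\alpha$ and an integer $n$ we associate the affine function and the reflection
\[
a(\eta)=n-\eta(\check\alpha),\qquad s_a\eta=\eta+a(\eta)\alpha
\]
on $\t^*$. Choose a generic $\zeta\in\t_\R^*$ that is positive on the coroots of~$\Sigma_P$. We order the pairs $a=(\alpha,n)$ with $\alpha\in\Sigma_P$ and $n\ge1$ by the times $t_a=n/\zeta(\check\alpha)$ at which the ray $t\zeta$ meets their hyperplanes.

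\begin{theo}\label{standard}
For $\Re Y$ in a neighbourhood of $\a_P^+$,
\begin{equation}\label{walk}
\Psi^P(Y,\mu)=e^{\mu(Y)}\sum_{r\ge0}\ \sum_{a_1<\dots<a_r}\ \prod_{i=1}^r\frac{k_{\alpha_i}}{n_i-\mu(\check\alpha_i)}\ e^{-\eta(Y)},
\end{equation}
where $a_i=(\alpha_i,n_i)$ and
\[
\eta=s_{a_r}\cdots s_{a_1}(0)=\sum_{i=1}^rn_i\,s_{\alpha_r}\cdots s_{\alpha_{i+1}}\alpha_i .
\]
The entry at $(S,S')$ involves only terms with $r=\dim\a_S^{S'}$. It converges normally as long as $\mu(\check\alpha)$ is not a positive integer for any $\alpha\in\Sigma_P\cap\Sigma^{S'}\setminus\Sigma^S$.
\end{theo}

\begin{proof}
Only linearly independent roots $\alpha_i$ contribute. Put $w_i=s_{\alpha_r}\cdots s_{\alpha_i}$, $t_i=t_{a_i}$ and $t_0=0$. Since $s_{a_i}$ fixes $t_i\zeta$, induction on $r$ gives
\begin{equation}\label{path}
\eta=\sum_{i=1}^r(t_i-t_{i-1})(\zeta-w_i\zeta).
\end{equation}
Let $H$ be in the closure of $\a_P^+$, with $\alpha_r(H)\ne0$. By linear independence, no $w_i$ fixes~$H$. As $\zeta$ and $H$ are dominant for a common positive system, we have $(\zeta-w_i\zeta)(H)>0$. Thus
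\begin{equation}\label{posit}
\eta(H)\ge c\max_in_i,\qquad|\eta|\le C\max_in_i .
\end{equation}
Together with (\ref{kprod}), this proves the assertions about the entries. By uniqueness, it remains to show that the series solves~(\ref{casimir}).

We work with finite combinations of the $e^{-\eta}$, on which $s_a$ acts by $e^{-\eta}\mapsto e^{-s_a\eta}$. For an alcove $A$ of the arrangement of all hyperplanes $a=0$ in $\t_\R^*$, we define
\begin{align*}
De^{-\eta}&=\bigl((\mu-\eta,\mu-\eta)-(\mu,\mu)\bigr)e^{-\eta},\\
V^Ae^{-\eta}&=\sum_{b=(\beta,n)}|\beta|^2k_\beta\,|b(\eta)|\,e^{-s_b\eta},
\end{align*}
where the sum is over the hyperplanes that strictly separate $\eta$ from~$A$. Let $a=(\alpha,n)$ define a wall of~$A$, with $a>0$ on $A$. Put $A'=s_aA$ and $R_a=1+k_\alpha s_a/a(\mu)$. We claim that
\begin{equation}\label{inter}
(D-V^{A'})R_a=R_a(D-V^A).
\end{equation}
The eigenvalues of $D$ at $s_a\eta$ and at $\eta$ differ by $|\alpha|^2a(\eta)a(\mu)$. Hence $[D,R_a]$ takes $e^{-\eta}$ to $|\alpha|^2k_\alpha a(\eta)e^{-s_a\eta}$, and so does $V^{A'}-V^A$. What remains of (\ref{inter}) is the identity $k_\alpha V^{A'}s_a=k_\alpha s_aV^A$. It holds because $s_aV^As_a$ is obtained from $V^{A'}$ by replacing each $k_\beta$ by $k_{s_\alpha\beta}$, which makes no difference by~(\ref{krefl}).

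For the first alcove on the ray $t\zeta$ we have $(D-V^A)1=0$. Let $A$ be a later one, and let $\psi_A$ be obtained from $1$ by applying the $R_a$ in the order in which the ray crosses the walls on its way to~$A$. The imaginary roots contribute $R_a=1$. By~(\ref{inter}), $(D-V^A)\psi_A=0$.

Now fix $\eta$. A contribution to the coefficient of $e^{-\eta}$ in $V^A\psi_A$ comes from an equation $\eta=s_b\eta'$ with $\eta'=s_{a_r}\cdots s_{a_1}(0)$, in which all $r+1$ roots are linearly independent. The roots and $\eta$ determine the integers in $a_1,\dots,a_r,b$. So there are finitely many possibilities, independent of~$A$, and the same is true for $\psi_A$ itself. Take $b=(\beta,n)$ with $\beta\in\Sigma_P$. For $A$ far enough, $b$ is negative on~$A$, so it separates $\eta'$ from $A$ if and only if $m=b(\eta')>0$. In that case $\eta=\eta'+m\beta$. Thus, coefficient by coefficient, $\psi_A$ becomes the series in~(\ref{walk}), and $V^A$ becomes multiplication by
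\[
\sum_{\beta\in\Sigma_P}|\beta|^2k_\beta\sum_{m\ge1}me^{-m\beta}.
\]
This is the potential in~(\ref{casimir}).
\end{proof}

\section{Crossing a wall}

Let $P,P'\in\CP(M_T)$ be adjacent, and put $\Sigma_0=\Sigma_P\setminus\Sigma_{P'}$. Let $R$ be the parabolic subgroup generated by $P$ and $P'$, with Levi component $G_0\supset T$. The roots in $\Sigma_0$ are proportional on $\a_{M_T}$, so at most one of them is real. Choose $Y_0$ with $\gamma_0=\exp Y_0\in T(\R)$ and $\Re Y_0\in\a_R^+$, such that $\gamma_0^\alpha\ne1$ for all roots $\alpha$ that are not real. For $\alpha\in\Sigma_0$ we define a function $\omega_\alpha$ as follows.
\begin{itemize}
\item If $\gamma_0^\alpha\ne1$, then $\omega_\alpha(s)=\pi e^{\pi ils}/\sin\pi s$, where $l$ is the odd integer with $|\alpha(Y_0)-\pi il|<\pi$.
\item If $\gamma_0^\alpha=1$, then $\omega_\alpha(s)=\pi e^{\alpha(Y_0)s}\cot\pi s$.
\end{itemize}
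We continue functions from the side of $P$ to that of $P'$ along a line through $Y_0$ parallel to~$\a_{M_T}$. If $\gamma_0$ is singular, we take the mean of the two continuations around~$Y_0$.

\begin{lemma}\label{connect}
The continuation of $\Psi^P(Y,\mu)$ is
\[
\Psi^{P'}(Y,\mu)\Bigl(1+\sum_{\alpha\in\Sigma_0}\frac{k_\alpha}{\mu(\check\alpha)}\Bigr)-\sum_{\alpha\in\Sigma_0}\Psi^{P'}(Y,s_\alpha\mu)\,k_\alpha\,\omega_\alpha(\mu(\check\alpha)).
\]
For $\alpha\in\Sigma_0$, the function $k_\alpha\Psi^P=k_\alpha\Psi^{P'}$ is holomorphic near $Y_0$, and
\[
k_\alpha\Psi^P(s_\alpha Y,\mu)=k_\alpha\Psi^P(Y,s_\alpha\mu).
\]
If $\gamma_0^\beta=1$ for $\beta\in\Sigma_0$, then $\Psi^P=g_1+g_2\log\beta(Y-Y_0)$ with $g_1$, $g_2$ holomorphic near~$Y_0$. These are identities of meromorphic functions of~$\mu$.
\end{lemma}

\begin{proof}
Take $\zeta=\zeta_R+\eps\zeta'$ with $\zeta_R\in(\a_R^*)^+$ and $\zeta'$ as in Theorem~\ref{standard}, and let $\eps\to0$. The relative order of any two pairs $a$ stabilises, and the pairs with $\alpha\in\Sigma_0$ come last. Each coefficient involves only finitely many sequences, so (\ref{walk}) holds for the limiting order.

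Let $e^{\mu(Y)}\psi(Y)$ be the part of the series in which all roots are in~$\Sigma_R$. For these terms, (\ref{path}) holds with $\zeta_R$, and (\ref{posit}) follows for $H\in\a_R^+$. Hence $\psi$ is holomorphic for $\Re Y$ near~$\a_R^+$. Since $k_\alpha k_{\alpha'}=0$ for $\alpha,\alpha'\in\Sigma_0$, we obtain
\begin{equation}\label{split}
\Psi^P(Y,\mu)=e^{\mu(Y)}\Bigl(\psi(Y)+\sum_{\alpha\in\Sigma_0}k_\alpha B\bigl(\mu(\check\alpha),e^{-\alpha(Y)}\bigr)\psi(s_\alpha Y)\Bigr),
\end{equation}
where $B(s,z)=\sum_{n\ge1}z^n/(n-s)$.

The function $B(s,z)+z^s\log(1-z)$ is holomorphic at $z=1$, which gives the assertion about the logarithm. Off the positive real axis we have the classical formula
\[
B(s,z)=B(-s,1/z)+\frac1s-\frac{\pi(-z)^s}{\sin\pi s}.
\]
For $z=e^{-\alpha(Y)}$ and $s=\mu(\check\alpha)$, we have $e^{\mu(Y)}(-z)^s=e^{\pi ils}e^{s_\alpha\mu(Y)}$. In the singular case we take the mean over the two adjacent odd integers~$l$.

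Substituting this in~(\ref{split}), we get a sum of series on the side of $P'$ with leading exponents $\mu$ and $s_\alpha\mu$. For generic $\mu$ these are incongruent modulo the root lattice, so each series solves (\ref{casimir}) by itself. The uniqueness principle, applied with $H\in\a_{P'}^+$ close to $\a_R^+$, identifies them. This gives the first formula and the identity
\[
k_\alpha e^{s_\alpha\mu(Y)}\psi(s_\alpha Y)=k_\alpha\Psi^{P'}(Y,s_\alpha\mu).
\]
The remaining assertions follow, because $k_\alpha\Psi^P=k_\alpha e^\mu\psi$.
\end{proof}

Now suppose that $\gamma_0^\beta=1$ for a real root $\beta\in\Sigma_0$. The connected centraliser of $\gamma_0$ contains a second maximal torus $T^\beta$, with $M_{T^\beta}=G_0$. A Cayley transform in that centraliser identifies its Lie algebra with $\t$, and its real points with $(\t(\R)\cap\ker\beta)\oplus i\R\check\beta$. Let $d_\beta=2$ if the reflection in $\beta$ on $T^\beta$ is realised in $G(\R)$, and let $d_\beta=1$ otherwise. Let $\tilde s_\beta$ be the reflection of $\t$ in the hyperplane $\beta(Y-Y_0)=0$. Reflections act on functions by substitution.

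For fixed $L$ and $\tau$, let $\Phi$ be the vector of the $\Phi_{S,L}(\exp Y,\tau)$ on~$T$. Let $\Phi^+$ be the corresponding vector on $T^\beta$, on the side of the points $Y_0+i\theta\check\beta$ with $\theta>0$. Its components are indexed by $\CL(G_0)$, which suffices to define $k_\beta\Phi^+$. It extends holomorphically to a neighbourhood of $Y_0$, since the system for these components is regular on the sector of~$R$.

\begin{lemma}\label{jump}
There are holomorphic functions $g^+$, $g^-$ and $g$ near $Y_0$ such that $\Phi=g^\pm+g\log|\beta(Y-Y_0)|$ for $\pm\beta(Y-Y_0)>0$. They satisfy
\begin{equation}\label{jumpeq}
g^--g^+=\frac{\pi i}{d_\beta}\,(1-\tilde s_\beta)\,k_\beta\Phi^+ .
\end{equation}
\end{lemma}

\begin{proof}
We start from Arthur's jump relation (\cite[Theorem~6.1]{a-ds}, \cite[\S13]{a-loc}; see \cite[\S4]{a-par} for the invariant distributions). It concerns the vector $I$ of the $I_S(\exp Y,f)$ for $f\in\CC(G)$. The function $k_\beta I$ is smooth at $Y_0$, and $I+\log|\beta(Y-Y_0)|\,k_\beta I$ is smooth up to the wall from either side. The two Taylor series satisfy (\ref{jumpeq}), with $I$ in place of~$\Phi$.

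The constant is that of $\mathfrak{sl}(2,\R)$, and for our measures it is found as follows. Write a rotation-invariant test function on that Lie algebra as $\varphi(\rho,r)$, where $\rho-r^2$ is the invariant quadratic form. Up to a common factor, the orbital integral at $y\check\beta$ is $\int\varphi(y^2+r^2,r)\,dr$, with weight $\frac12|\check\beta|\log(1+r^2/y^2)$. The orbit of $i\theta\check\beta$ has $d_\beta$ sheets, each contributing $\int_{\pm r>\theta}\varphi(r^2-\theta^2,r)\,dr$. Let $A(\theta)$ be the Taylor series of $\int_{-\theta}^\theta\varphi(r^2-\theta^2,r)\,dr$. The odd part of the contribution of each sheet is $-A(\theta)/2$, so $(1-\tilde s_\beta)I^+$ corresponds to $d_\beta A(iy)$. The Taylor series of
\[
{\textstyle\frac12}\int\varphi(y^2+r^2,r)\log(y^2+r^2)\,dr
\]
for $y<0$, minus the one for $y>0$, is $\pi iA(iy)$. This gives the constant in~(\ref{jumpeq}).

It remains to pass to the kernels. For generic $\chi$, Lemma~\ref{connect} shows that every solution of (\ref{system}) on one side of $Y_0$ has the form $g_1+g_2\log\beta(Y-Y_0)$. Here $g_2$ is given by the monodromy, and the holomorphy of $g_1$ and $g_2$ means that certain Cauchy integrals around the wall vanish. Since the solutions form a vector bundle, the same form holds for all~$\chi$, and $g_1$, $g_2$ depend continuously on the solution. Thus on either side $\Phi$ has the stated form, with coefficients continuous in~$\tau$. The extension of $\Phi^+$ is continuous in $\tau$ as well. We may therefore compare expansions at $Y_0$ under the integral~(\ref{kernel}) whenever $\hat f$ has compact support. By the uniqueness of kernels, the two logarithmic coefficients agree and (\ref{jumpeq}) holds.
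\end{proof}

\section{The coefficients}

We fix $L$ and $\tau\in T_{L_1}^L$, and assume that $\tau$ is \emph{generic}. By this we mean that its central character $\lambda\in i\a_L^*$ is not orthogonal to any root outside~$L$. Let $U$ be a connected component of the set of all $Y$ such that $\exp Y\in T(\R)$ and $e^{\alpha(Y)}\ne1$ for all imaginary roots~$\alpha$. It is convex and stable under~$\a_{M_T}$. We put $U_P=\{Y\in U:\Re Y\in\a_P^+\}$.

An exponential polynomial on $\t$ is a finite sum $C=\sum_\nu C_\nu$ with $C_\nu(Y)=c_\nu(Y)e^{\nu(Y)}$ and polynomials~$c_\nu$. If $\Psi(Y,\mu)$ is holomorphic at the exponents $\nu$ of~$C$, we put
\[
\Psi[C](Y)=\sum_\nu c_\nu(\partial_\mu)\Psi(Y,\mu)\big|_{\mu=\nu}.
\]
If the $c_\nu$ are constants, this is just $\sum c_\nu\Psi(Y,\nu)$. In the same way, $\omega(\partial_\alpha)C$ denotes the result of applying the rule $e^\mu\mapsto\omega(\mu(\check\alpha))e^\mu$.

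For $S\in\CL(M_T)$, let
\[
\Omega_S=\{\nu\in\t^*:\nu(\check\alpha)\notin\R\mbox{ for all non-imaginary }\alpha\in\Sigma^S\}.
\]
By Theorem~\ref{standard}, $\Psi_S^{P\cap S'}$ is holomorphic on $\Omega_{S'}$. For $Q\in\CP(S)$, the function $\Phi_{Q,L}(\exp Y,\tau)$ is an exponential polynomial on $U$, given explicitly by (\ref{PhiP}) and fact~2.

\begin{theo}\label{main}
There are unique exponential polynomials $C_S^{P,U}$ with exponents in $\t^*(\tau)\cap\Omega_S$ such that
\begin{equation}\label{expansion}
\Phi_{S,L}(\exp Y,\tau)=\sum_{S'\in\CL(S)}\Psi_S^{P\cap S'}\bigl[C_{S'}^{P,U}\bigr](Y),\qquad Y\in U_P .
\end{equation}
Their exponents have non-positive real part on $\a_P^+$. They are determined by the following two rules.

(i) If $P\subset Q\in\CP(S)$ and $\Re\nu(\xi)\ge0$ for some $\xi\in\a_Q^+$, then
\[
\bigl(C_S^{P,U}\bigr)_\nu=\bigl(\Phi_{Q,L}(\exp(\cdot),\tau)\bigr)_\nu .
\]

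(ii) If $P$ and $P'$ are adjacent and $Y_0\in U$ is chosen as in the preceding section, then the vectors $C^{P,U}=(C^{P,U}_S)_S$ satisfy
\begin{align*}
C^{P',U}=C^{P,U}&+\sum_{\alpha\in\Sigma_0}\bigl(\partial_\alpha^{-1}-s_\alpha\,\omega_\alpha(\partial_\alpha)\bigr)k_\alpha C^{P,U}\\
&+\frac{\pi i}{d_\beta}\,(1-\tilde s_\beta)\,k_\beta C^{R,U^+}.
\end{align*}
The last term is present only if $e^{\beta(Y_0)}=1$ for a real root $\beta\in\Sigma_0$. It refers to the torus $T^\beta$ and to the component $U^+$ containing $Y_0+i\theta\check\beta$ for small $\theta>0$.
\end{theo}

Let us explain first how the rules determine $(C_S^{P,U})_\nu$. There is always a $Q\in\CP(S)$ as in~(i), because a closed half-space of $\a_S$ meets some chamber. Choose $P_0\subset Q$ and a gallery $P_0,\dots,P_n=P$ in $\CP(M_T)$. Then $(C_S^{P,U})_\nu$ is the term given by (i) for~$P_0$, plus $n$ increments given by~(ii). Each increment contains a factor $k_\alpha$, so it involves only components $S'$ with $\dim\a_{S'}=\dim\a_S-1$. The recursion therefore ends after at most $\dim\a_S^G$ steps. Together with (\ref{walk}) and~(\ref{PhiP}), this expresses $\Phi_{S,L}$ in terms of Plancherel densities and the Fourier transforms of ordinary orbital integrals.\medskip

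\begin{proof}
We begin with three remarks on the sets $\Omega_S$.

First, if $\alpha\notin\Sigma^S$, then $\Omega_{S_\alpha}$ and $s_\alpha\Omega_{S_\alpha}$ are contained in~$\Omega_S$. The first inclusion is obvious. For the second, let $\delta\in\Sigma^S$ be such that $s_\alpha\delta$ is imaginary. Then both roots vanish on $\a_S$, while $\alpha$ does not. Hence $\delta=s_\alpha\delta$ is imaginary.

Second, let $\beta\notin\Sigma^S$ be real. The set $\Omega_{S_\beta}$ formed for the torus $T^\beta$ is stable under $s_\beta$, because $\beta$ is imaginary for that torus. It is contained in the set $\Omega_S$ formed for~$T$. Indeed, a root of $S$ that is imaginary for $T^\beta$ vanishes on $\a_S+\a_{G_0}=\a_{M_T}$.

Third, the exponents of $\Phi_{Q,L}$ lie in $\Omega_S$ for $Q\in\CP(S)$. In~(\ref{PhiP}), the condition $d\ne0$ forces $L\cap wS=L_1$. By fact~2, $\Phi_{Q,L}$ is thus a linear combination of functions $\Phi^{M_T}_{M_T,w'L_1}(\gamma,w'\tau)$ with $w'L\cap S=w'L_1\subset M_T$. For an exponent $\nu$ of such a function, $i\Im\nu$ is $M_T(\C)$-conjugate to~$w'\lambda$. As $\tau$ is generic, the roots of $S$ orthogonal to $w'\lambda$ belong to $w'L_1$, and hence to~$M_T$.

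We now prove all assertions about the component $S$, for all tori at once, by induction on $\dim\a_S$. By the inductive assumption we can define
\[
C_S^{P,U}=\Phi_{S,L}(\exp(\cdot),\tau)-\sum_{S'\supsetneq S}\Psi_S^{P\cap S'}\bigl[C_{S'}^{P,U}\bigr]
\]
on~$U_P$, and this definition is forced by~(\ref{expansion}). Inductively, $\partial(z)C_{S'}^{P,U}=\chi(z)C_{S'}^{P,U}$ for $z\in S(\t)^W$. So the terms that we subtract are the $S$-components of solutions of~(\ref{system}), whose sum agrees with $\Phi$ in all components $S'\supsetneq S$. It follows that $\partial(z)C_S^{P,U}=\chi(z)C_S^{P,U}$. Thus $C_S^{P,U}$ is an exponential polynomial with exponents in $\t^*(\tau)$.

Along a ray in a direction $H\in\a_P^+$, the function $\Phi_{S,L}$ grows at most polynomially by Lemma~\ref{growth}. So do the subtracted terms, by the inductive assumption. Hence the exponents of $C_S^{P,U}$ have non-positive real part on~$\a_P^+$.

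Next let $P\subset Q\in\CP(S)$ and $\xi\in\a_Q^+$. In the series for $\Psi_S^{P\cap S'}$ with $S'\ne S$, no root $\alpha_i$ vanishes at~$\xi$. By~(\ref{posit}), the subtracted terms tend to zero along $Y+t\xi$. By Theorem~\ref{asym}, the same is therefore true of $C_S^{P,U}-\Phi_{Q,L}$, for every $Y\in U_P$. This proves~(i).

To prove the $S$-component of~(ii), we continue (\ref{expansion}) across the wall. By the first remark, all terms in the $(S,S')$-entry of the formula of Lemma~\ref{connect} are holomorphic on $\Omega_{S'}$. For $S'=S$ that entry is trivial. So the continuation of $\Phi$ is obtained by applying $\Psi^{P'}$ to the first line of~(ii). If $\exp Y_0$ is regular, this is $\Phi$ on~$U_{P'}$.

Otherwise the continuation is $g^++g\log|\beta(Y-Y_0)|$, and we have to add the expression~(\ref{jumpeq}). In the components that enter its $S$-component, we have $\Phi^+=\Psi^R[C^{R,U^+}]$ by the inductive assumption for~$T^\beta$. Theorem~\ref{standard} for that torus shows that $\Psi^R$ is the block of the matrix $e^\mu\psi$ in (\ref{split}) that is indexed by $\CL(G_0)$. Hence
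\[
k_\beta\Phi^+=\Psi^{P'}\bigl[k_\beta C^{R,U^+}\bigr],
\]
which makes sense by the second remark. The reflection $\tilde s_\beta$ differs from $s_\beta$ by a translation in $2\pi i\Z\check\beta$, which leaves $\psi$ unchanged. By Lemma~\ref{connect}, it can therefore be moved inside the bracket. Thus $\Phi_S$ on $U_{P'}$ is obtained by applying $\Psi^{P'}$ to the whole right-hand side of~(ii). The components $S'\supsetneq S$ of that vector are the $C_{S'}^{P',U}$ by induction, so its $S$-component is $C_S^{P',U}$.

Finally, let $\nu\notin\Omega_S$. By the first two remarks, the increments in (ii) contribute nothing to the exponent $\nu$ in the component~$S$. So $(C_S^{P,U})_\nu$ is independent of~$P$. Choosing $P$ as in~(i), we see from the third remark that it vanishes. This completes the induction.
\end{proof}

{\noindent\it Example.} Let $G=\mathrm{SL}(2,\R)$, let $T$ be the split torus with positive root $\beta$, and let $U=\t(\R)$. Then $Y_0=0$ and $d_\beta=1$. For a representation in the discrete series we have $C_G^{P,U}=0$. Rule (i) removes the growing exponential, and rule (ii) recovers the other one from the compact torus. This is Arthur's character formula~\cite{a-ds}.

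For the spherical principal series with $s=\mu(\check\beta)$, rule (i) alone determines the coefficients, and rule (ii) becomes a test of all our normalisations. The Plancherel density is proportional to $s\tan\frac{\pi s}2$. By~(i), the coefficients of $e^\mu$ in $C_T^{P,U}$ and $C_T^{\bar P,U}$ are
\[
\mp\frac{|\check\beta|}4\Bigl(\frac1s+\frac\pi{\sin\pi s}\Bigr).
\]
On the other hand, $C_G^{P,U}=\frac12(e^\mu+e^{-\mu})$. On the compact torus,
\[
\Phi^+_G(i\theta\check\beta)=\frac{\cos s(\theta-\frac\pi2)}{2\cos\frac{\pi s}2},\qquad0<\theta<\pi .
\]
The increment of the coefficient of $e^\mu$ in (ii) is therefore
\[
\frac{|\check\beta|}2\Bigl(\frac1s+\pi\cot\pi s+\pi\tan\frac{\pi s}2\Bigr)=\frac{|\check\beta|}2\Bigl(\frac1s+\frac\pi{\sin\pi s}\Bigr),
\]
as it should be.

\end{document}
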